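\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\bL}{\bar{\mathrm{L}}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Hor}{\mathrm{Hor}}
\newcommand{\Ver}{\mathrm{Ver}}
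\newcommand{\dbar}[1]{\frac{\rd #1}{2\pi\ri}}

\title{Directed and stable landscapes as scaling limits of\\ inhomogeneous last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the scaling limits of exponential last passage percolation with arbitrary rates $a_i+b_j$, as functions of both endpoints and jointly at several times. The first three power sums of the reciprocal parameters serve as height, space and time. In these coordinates the passage times converge to the directed landscape under a Lindeberg condition. Without that condition, and subject to a nondegeneracy assumption, the limits are random sheets indexed by finite measures. These sheets form a semigroup under metric composition, obey a L\'evy--Khintchine formula, and have Fredholm determinant transition probabilities.

As an application we treat i.i.d.\ parameters, which include TASEP with random particle speeds. The limit is the directed landscape in every strictly concave direction. At the boundary of the concave sector we obtain a new family of scale invariant random directed metrics, the stable landscapes, in which the $1:2:3$ scaling is replaced by $1:2:\gamma$ with $2<\gamma<3$.
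\end{abstract}

\section{Introduction}

Liu and Tripathi \cite{LT26} recently found a Fredholm determinant formula for inhomogeneous directed last passage percolation (DLPP) from a general boundary path, with a view to asymptotic analysis. This raises the question of which scaling limits the model has. We first recall the answer for constant parameters, in coordinates that make sense in general.

Let $(a_i)_{i\in\Z}$ and $(b_j)_{j\in\Z}$ be positive, and let $\omega(i,j)$ be independent exponential variables of rate $a_i+b_j$. In the notation of \cite{LT26}, $a_i=\zeta-\alpha_i$ and $b_j=\beta_j-\zeta$, for any $\zeta$ that separates the two sequences. For $\bu=(i,j)$ and $\bv=(i',j')$ with $i<i'$ and $j<j'$, let $\rL(\bu,\bv)$ be the largest weight of an up/right path from $\bu+(1,1)$ to $\bv$. It involves the columns in $(i,i']$ and the rows in $(j,j']$. With sums over these columns and rows, set
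\begin{equation}
H(\bv)-H(\bu)=\sum \frac1{a}+\sum\frac1{b},\qquad
X(\bv)-X(\bu)=\sum \frac1{2a^2}-\sum\frac1{2b^2},
\end{equation}
\begin{equation}
\mu(\bu,\bv)=\sum a^{-3}\delta_{-1/a}+\sum b^{-3}\delta_{1/b},\qquad
\bL(\bu,\bv)=\rL(\bu,\bv)-H(\bv)+H(\bu).
\end{equation}
This defines the \emph{height} $H$ and the \emph{position} $X$ on $\Z^2$ up to additive constants. The total mass of the measure $\mu(\bu,\bv)$ is the elapsed \emph{time}. Let $\cL$ be the directed landscape \cite{DOV22}.

\begin{prop}[{\cite[Theorem 1.7]{DV21}}]\label{prop:DV}
Suppose $a_i=b_j=N$ for all $i,j$. Give the point $(i,j)$ the coordinates $X=(i-j)/(2N^2)$ and $t=(i+j)/N^3$. In these coordinates $\bL$ converges in law to $\cL$ as $N\to\infty$, uniformly on compact sets.
\end{prop}

We now let the parameters depend on $N$ in an arbitrary way. This dependence is usually left out of the notation, and limits are as $N\to\infty$. Attach the number $\theta=-1/a_i$ to column $i$ and its horizontal edges, and $\theta=1/b_j$ to row $j$ and its vertical edges.

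\begin{defn}
A \emph{slice} $\Sigma$ is a down/right lattice path. The function $X$ increases along it, and $\Sigma(x)$ denotes its last vertex with $X\le x$. A sequence of slices is \emph{fine} if, for every $K$, it eventually crosses the window $\{|X|\le K\}$ and the largest $|\theta|$ among its edges meeting that window tends to $0$.

Let $\cM$ be the set of finite measures $\mu=\tau\delta_0+\sum_k|\theta_k|^3\delta_{\theta_k}$, with $\tau\ge0$ and $\theta_k\in\R\setminus\{0\}$, under the weak topology. We call $\mu$ \emph{regular} if $\int\mu(\rd\theta)/|\theta|=\infty$, that is, if $\tau>0$ or $\sum\theta_k^2=\infty$. We set
\begin{equation}
\Lambda_\mu(z)=\int\frac{z^2}{1-\theta z}\,\mu(\rd\theta),\qquad
I_\mu=\{z\in\R:\theta z<1\text{ for all }\theta\in\operatorname{supp}\mu\}.
\end{equation}
\end{defn}

Write $(\cS\circ\cS')(x,y)=\sup_w[\cS(x,w)+\cS'(w,y)]$. Throughout, $W$ is a two-sided Brownian motion of variance $2$, independent of everything else.

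\begin{thm}\label{thm:main}
For each regular $\mu\in\cM$ there is a random continuous function $\cS_\mu:\R^2\to\R$ with the following property. Let $\Sigma_0,\dots,\Sigma_r$ be fine slices with $\Sigma_0(0)\le\dots\le\Sigma_r(0)$ coordinatewise. Suppose that each $\mu(\Sigma_{k-1}(0),\Sigma_k(0))$ converges to a regular measure $\mu_k$. Then
\begin{equation}\label{eq:main}
\bL(\Sigma_k(x),\Sigma_l(y))\longrightarrow(\cS_{\mu_{k+1}}\circ\dots\circ\cS_{\mu_l})(x,y)
\end{equation}
in law, jointly in $0\le k<l\le r$ and uniformly on compact sets of $(x,y)$. The $r$ sheets on the right are independent. Moreover:
\begin{enumerate}[(a)]
\item $\cS_{\tau\delta_0}$ has the law of $\cL(\cdot,0;\cdot,\tau)$.
\item The law of $\cS_\mu$ is continuous in $\mu$. For independent sheets, $\cS_\mu\circ\cS_\nu$ has the law of $\cS_{\mu+\nu}$.
\item For $z\in I_\mu$, the function $y\mapsto\sup_x[W(x)-2zx+\cS_\mu(x,y)]$ has increments with the law of those of $W(y)-2zy$.
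\item For $z<w$ in $I_\mu$,
\begin{equation}\label{eq:LK}
\log\E\exp\Big((w-z)\sup_x\big[W(x)-2x(w\mathbf 1_{x>0}+z\mathbf 1_{x<0})+\cS_\mu(x,0)\big]\Big)=\int_z^w\Lambda_\mu(s)\,\rd s.
\end{equation}
In particular, the law of $\cS_\mu$ determines $\mu$.
\item The probabilities $\prob(\cS_\mu(x_p,y_l)\le g_l-f_p\text{ for all }p,l)$ are the Fredholm determinants of Proposition \ref{prop:limit}.
\end{enumerate}
\end{thm}

\begin{rmk}
Theorem \ref{thm:main} parallels the classical limit theorem for triangular arrays. The measure $\mu$ is the canonical measure, its atom at $0$ is the Gaussian part, and \eqref{eq:LK} is the L\'evy--Khintchine formula. Sets of bounded mass are relatively compact in $\cM$, so the measures converge along a subsequence whenever the time stays bounded.

There are two restrictions. We do not treat limits $\mu$ that are not regular; for these the sheet can equal $-\infty$ on a half-plane. Also, the convergence is uniform in space but only finite-dimensional in time.
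\end{rmk}

\begin{rmk}
Slices need not be straight, so general boundary paths are covered. If $-H$ converges uniformly to $f$ on a window of $\Sigma_0$, then the passage time from that window to $\Sigma_1(y)$, minus $H(\Sigma_1(y))$, converges to $\max_x[f(x)+\cS_{\mu_1}(x,y)]$.

Two symmetries are immediate. Adding a constant to $X$ shows that $\cS_\mu(x+c,y+c)$ has the law of $\cS_\mu(x,y)$. Dividing all parameters by $\lambda$ shows that
\begin{equation}\label{eq:scaling}
\cS_{\mu^\lambda}(\lambda^2x,\lambda^2y)\overset{d}{=}\lambda\,\cS_\mu(x,y),\qquad
\mu^\lambda=\lambda^3\tau\delta_0+\sum|\lambda\theta_k|^3\delta_{\lambda\theta_k}.
\end{equation}
\end{rmk}

\begin{rmk}
Earlier limit theorems for this model concern a single source. El Karoui \cite{EK07} proved Tracy--Widom fluctuations with one inhomogeneous sequence. Finitely many exceptional parameters were treated in \cite{BBP05,BP08}, and at two times in \cite{JR22}. Dimitrov \cite{Dim24} constructed line ensembles with infinitely many such parameters, from infinite products of the same kind as ours. Finite-time formulas for general initial data are in \cite{BLSZ23,MR25,LT26}. To our knowledge, convergence as a function of both endpoints is new already for bounded i.i.d.\ parameters.
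\end{rmk}

\subsection{Two specializations}

\subsubsection{The directed landscape}

Since $\cL$ is built from independent sheets by composition, (a) and (d) give a Lindeberg--Feller theorem.

\begin{cor}
Suppose the times between consecutive fine slices have positive finite limits. If the smallest parameter between $\Sigma_0(0)$ and $\Sigma_r(0)$ tends to infinity, then the limit in \eqref{eq:main} is the directed landscape at the limiting times. Conversely, if the $\mu_k$ are regular and the limit is the directed landscape, then this smallest parameter tends to infinity.
\end{cor}

No ordering, boundedness or limiting distribution of the parameters is needed, and the aspect ratio is arbitrary.

\subsubsection{Exceptional rows and columns}

For $\theta\ne0$ put $y_\theta=y+\theta|\theta|/2$, and define the \emph{Brownian line}
\begin{equation}
\cB_\theta(x,y)=\begin{cases}W(y_\theta)-W(x)-2(y-x)/\theta-2|\theta|,&\theta(y_\theta-x)\ge0,\\-\infty,&\text{otherwise.}\end{cases}
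\end{equation}

\begin{prop}\label{prop:line}
For regular $\mu$, the sheet $\cS_{\mu+|\theta|^3\delta_\theta}$ has the law of $\cS_\mu\circ\cB_\theta$, with independent factors.
\end{prop}

Together with (a) and (b), this describes every $\cS_\mu$ as a limit of Airy sheets composed with Brownian lines.

\subsection{Applications}

Let $(a_i)$ and $(b_j)$ be independent i.i.d.\ sequences, not depending on $N$, with $\E a^{-3}<\infty$ and $\E b^{-2}<\infty$. For a scale $\sigma=\sigma_N$ and $0\le s<t$, define
\begin{equation}
\bu_N(x,s)=\Big(\Big\lfloor \frac{Ns\,\E b^{-2}+2\sigma^2x}{\E a^{-2}}\Big\rfloor,\lfloor Ns\rfloor\Big),\qquad
\cL_N(x,s;y,t)=\sigma^{-1}\bL(\bu_N(x,s),\bu_N(y,t)).
\end{equation}
The centering in $\bL$ uses the realized parameters.

The new limits are defined as follows. Fix $2<\gamma<3$. Let $\Pi=\{(s_k,\theta_k)\}$ be a Poisson process on $(0,\infty)^2$ with intensity $\rd s\,\gamma\theta^{-\gamma-1}\rd\theta$. Let $\xi(s)$ be the compensated sum of $\theta_k^2/2$ over $s_k\le s$, which is a $\gamma/2$-stable L\'evy process. Almost surely, all the measures $\mu_{s,t}=\sum_{s<s_k\le t}\theta_k^3\delta_{\theta_k}$ are finite and regular.

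By Theorem \ref{thm:main}(b) and Kolmogorov's extension theorem, given $\Pi$ there are sheets $\cS_{s,t}$ with the laws of $\cS_{\mu_{s,t}}$, independent over disjoint intervals, such that $\cS_{s,t}\circ\cS_{t,t'}=\cS_{s,t'}$ almost surely for each $s<t<t'$. The \emph{$\gamma$-stable landscape} is
\begin{equation}
\cL_\gamma(x,s;y,t)=\cS_{s,t}(x-\xi(s),y-\xi(t)).
\end{equation}

\begin{thm}\label{thm:iid}
The following limits hold in law, jointly at finitely many times and uniformly on compact sets in space.
\begin{enumerate}[(i)]
\item If $\E b^{-3}<\infty$ and $\sigma^3=N(\E b^{-3}+\E a^{-3}\,\E b^{-2}/\E a^{-2})$, then $\cL_N\to\cL$ for almost every realization of the parameters.
\item If $\prob(b<r)\sim cr^3$ as $r\downarrow0$ and $\sigma^3=cN\log N$, then $\cL_N\to\cL$.
\item If $\prob(b<r)\sim cr^\gamma$ with $2<\gamma<3$ and $\sigma=(cN)^{1/\gamma}$, then $\cL_N\to\cL_\gamma$.
\end{enumerate}
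In (ii) and (iii) the law is averaged over the parameters. The process $\cL_\gamma$ satisfies the composition law, has stationary independent increments in time, and is invariant under spatial translations. Its one-point laws have no atoms, and for every $\lambda>0$,
\begin{equation}\label{eq:stable}
\lambda^{-1}\cL_\gamma(\lambda^2x,\lambda^\gamma s;\lambda^2y,\lambda^\gamma t)\overset{d}{=}\cL_\gamma(x,s;y,t).
\end{equation}
\end{thm}

For i.i.d.\ $\alpha_i$ and $\beta_j$, the direction of $\bu_N$ sweeps out the strictly concave sector of the limit shape as $\zeta$ runs through the gap between their supports \cite{SK99,Emr16}. Case (i) covers the whole open sector. Cases (ii) and (iii) occur on its boundary, where $\zeta$ is the lower edge of the support of $\beta_j$. For constant $a_i$ the model is TASEP with random particle speeds, and this boundary is the critical density of the platoon transition of \cite{KF96,Eva96}. The fluctuations on the two sides of such a transition were found, in a related model, by Gravner, Tracy and Widom \cite{GTW02}. Theorem \ref{thm:iid} gives the limit at the transition itself, with fluctuation exponent $1/\gamma$ and spatial exponent $2/\gamma$.

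\medskip

Section \ref{sec:formula} derives a Fredholm determinant for several sources and targets and takes its limit. Section \ref{sec:tight} proves tightness. These are combined in Section \ref{sec:proof} to prove Theorem \ref{thm:main} and Proposition \ref{prop:line}. Theorem \ref{thm:iid} is proved in Section \ref{sec:iid}.

\section{A Fredholm determinant and its limit}\label{sec:formula}

\subsection{The finite determinant}

Consider columns $1,\dots,n$ and rows $1,\dots,m$. Put
\[
A_i(z)=\prod_{k\le i}(1+z/a_k),\qquad B(z)=B_m(z)=\prod_{j\le m}(1-z/b_j).
\]
Let $\rC$ and $\Gamma$ be positively oriented contours in the left and right half-planes, enclosing the points $-a_i$ and $b_j$ respectively. Given heights $s_i$, define
\[
h(i,0)=s_i,\qquad h(0,j)=-\infty,\qquad h(i,j)=\omega(i,j)+\max\{h(i-1,j),h(i,j-1)\}.
\]
The next lemma is an integrated form of the transition formula of Johansson and Rahman \cite{JR22}. We include a proof.

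\begin{lm}\label{lm:det}
Let $s_1\le\dots\le s_n<t_1\le\dots\le t_n$. Set $q_i(z)=e^{-t_iz}A_{i-1}(z)$ and $p_k(z)=e^{s_kz}/A_k(z)$. Let $U(i,k)$ and $M(i,k)$ be the integrals of $q_ip_k/B$ against $\rd z/2\pi\ri$ over $\rC$ and $\Gamma$. Then
\begin{equation}
\prob(h(i,m)\le t_i\text{ for all }i)=\det(U+M)/\det U.
\end{equation}
\end{lm}

\begin{proof}
First let the $s_k$ be independent, with smooth densities whose supports $J_1<\dots<J_n$ are disjoint compact intervals. Define row vectors $r_i^m(t)$ by
\[
r_i^m(t)_k=\frac{B_m(-a_i)}{a_i}\int e^{-(z+a_i)t}\,\frac{A_{i-1}(z)}{A_k(z)B_m(z)}\,\E e^{(z+a_k)s_k}\,\dbar z ,
\]
integrating downward along a vertical line to the left of all poles. We claim that for all $t_1\le\dots\le t_n$ the probability equals the determinant $r_1^m(t_1)\wedge\dots\wedge r_n^m(t_n)$.

Moving the contour to the left shows that $r_i^m(t)_k=0$ for $t\le\min J_k$. For $m=0$, the diagonal entries are $\prob(s_i\le t_i)$, and moving the contour to the right shows that $r_i^0(t)_k=0$ when $i>k$ and $t\ge\max J_k$. If some $t_i\le\min J_i$, then the first $i$ rows are supported in $i-1$ columns, and both sides vanish. Otherwise the matrix is triangular. This proves the claim for $m=0$.

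For the induction step write $r_i=r_i^m$, $\tilde r_i=r_i^{m+1}$ and $\lambda_i=a_i+b_{m+1}$. The integral formula gives
\begin{equation}\label{eq:rows}
\lambda_ie^{\lambda_it}r_i(t)=\big(e^{\lambda_it}\tilde r_i(t)\big)',\qquad
\tilde r_i'(t)\text{ is a scalar multiple of }\tilde r_{i+1}(t).
\end{equation}
The event at level $m+1$ is $\{h(i,m)\le t_i^*\text{ for all }i\}$, where $t^*_{n+1}=\infty$ and $t_i^*=\min(t_i,t^*_{i+1})-\omega(i,m+1)$. The $t_i^*$ increase with $i$. Put
\[
V_i(t)=\tilde r_1(\min(t_1,t))\wedge\dots\wedge\tilde r_i(\min(t_i,t)).
\]
The second part of \eqref{eq:rows} and the ordering of the $t_i$ give $V_i'(t)\wedge\tilde r_{i+1}(t)=0$. Integration by parts then yields, for $\bar t\le t_{i+1}$,
\[
\int_{-\infty}^{\bar t}\lambda_{i+1}e^{-\lambda_{i+1}(\bar t-t)}\,V_i(t)\wedge r_{i+1}(t)\,\rd t=V_i(\bar t)\wedge\tilde r_{i+1}(\bar t)=V_{i+1}(\bar t).
\]
Hence averaging $r_1(t_1^*)\wedge\dots\wedge r_i(t_i^*)$ over $\omega(1,m+1),\dots,\omega(i,m+1)$, in this order, gives $V_i(t^*_{i+1})$. The case $i=n$ is the claim for $m+1$.

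Finally let the densities tend to point masses. Since $s_n<t_1$, the contour can be closed to the right, and both sides pass to the limit. The matrix $U$ is triangular with diagonal entries $a_ie^{(t_i-s_i)a_i}/B(-a_i)$, which accounts for the prefactors.
\end{proof}

\subsection{Several sources and several targets}

Let $\rC=\rC_1,\rC_2,\dots$ be nested contours in the left half-plane, from innermost to outermost. For a list of functions $\phi=(\phi_1,\dots,\phi_k)$, define
\begin{equation}\label{eq:X}
\cX[\phi](u,v)=\sum_{r=1}^k(-1)^{r-1}\sum_{l_1<\dots<l_r}\frac{\phi_{l_r}(u)}{\phi_{l_1}(v)}
\oint_{\rC_2}\dbar{w_2}\cdots\oint_{\rC_r}\dbar{w_r}\,
\frac{\prod_{e=2}^r\phi_{l_{e-1}}(w_e)/\phi_{l_e}(w_e)}{\prod_{e=1}^r(w_{e+1}-w_e)},
\end{equation}
where $w_1=v$ and $w_{r+1}=u$.

\begin{prop}\label{prop:fred}
Let $\bu_p=(k_p,0)$ and $\bv_l=(i_l,m)$, where $0=k_1<\dots<k_d<i_1<\dots<i_{d'}=n$. Let $\mathsf f_1<\dots<\mathsf f_d<\mathsf g_1<\dots<\mathsf g_{d'}$. Set $\psi_l(z)=e^{-\mathsf g_lz}A_{i_l}(z)$ and $\chi_p(z)=e^{\mathsf f_pz}/A_{k_p}(z)$. Then
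\[
\prob(\rL(\bu_p,\bv_l)\le\mathsf g_l-\mathsf f_p\text{ for all }p,l)=\det(\mathrm I+\mathsf K),
\]
where $\mathsf K$ acts on $\Gamma$ with measure $\rd u/2\pi\ri$ and has kernel
\begin{equation}\label{eq:K}
\mathsf K(u,u')=\oint_{\rC}\frac{B(v)}{B(u)}\,\cX[\psi_1,\dots,\psi_{d'}](u,v)\,\cX[\chi_d,\dots,\chi_1](u',v)\,\dbar v .
\end{equation}
\end{prop}

The passage from $\det(U+M)$ to a Fredholm determinant follows \cite{LT26}, and $\cX$ plays the part of their characteristic function. We use one such function at each end. The alternating sum in \eqref{eq:X} is a form of the hitting operator of \cite{MQR21}.

\begin{proof}
Apply Lemma \ref{lm:det} with $s_k=\mathsf f_p$ for $k_p<k\le k_{p+1}$ and $t_i=\mathsf g_l$ for $i_{l-1}<i\le i_l$, where $k_{d+1}=n$ and $i_0=0$. By monotonicity of passage times, its event is the one above. Write $\langle f,g\rangle=\oint_\rC fg\,\rd z/2\pi\ri$.

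Let $P_lf$ be $\psi_l$ times the sum of the principal parts of $f/\psi_l$ inside $\rC$. For $w$ outside $\rC$,
\[
P_lf(w)=\psi_l(w)\oint_\rC\frac{f(v)}{\psi_l(v)(w-v)}\dbar v.
\]
So $\cX[\psi]$ is the kernel of $\mathrm I-(\mathrm I-P_{d'})\cdots(\mathrm I-P_1)$. Let $i_{l-1}<i\le i_l$. Then $q_i/\psi_{l'}$ is entire for $l'<l$, while $q_i/\psi_l$ is rational and vanishes at infinity. Hence $P_{l'}q_i=0$ for $l'<l$, and $P_lq_i=q_i$. Similarly, for $k_p<k\le k_{p+1}$, the ratio $p_k/\chi_{p'}$ is entire for $p'>p$, while $p_k/\chi_p$ is rational and vanishes at infinity. Therefore
\begin{equation}\label{eq:reproduce}
\langle q_i,\cX[\psi](u,\cdot)\rangle=q_i(u),\qquad\langle p_k,\cX[\chi](u,\cdot)\rangle=p_k(u).
\end{equation}

The functions $\cX[\chi](u',\cdot)$ and $A_n\cX[\psi](u,\cdot)$ are analytic inside $\rC$. The $q_i/B$ form a basis of the analytic functions modulo multiples of $A_n$. So $\cX[\chi](u',\cdot)=\sum_ic_i\,q_i/B$ modulo $A_n$, and the second identity in \eqref{eq:reproduce} gives $c_i=\sum_kp_k(u')U^{-1}(k,i)$. The first identity now gives
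\[
\mathsf K(u,u')=\sum_{i,k}\frac{q_i(u)}{B(u)}\,U^{-1}(k,i)\,p_k(u').
\]
This kernel has finite rank, and $\det(\mathrm I+\mathsf K)=\det(\mathrm I+U^{-1}M)$.
\end{proof}

\subsection{The limit}

Put $\Phi_\mu(z)=\exp\int_0^z\Lambda_\mu$. For any $\bu\le\bv$, write $\Delta H=H(\bv)-H(\bu)$ and $\Delta X=X(\bv)-X(\bu)$. Taking logarithmic derivatives shows that
\begin{equation}\label{eq:symbol}
\Psi_{\bu,\bv}(z):=\frac{\prod(1+z/a)}{\prod(1-z/b)}=e^{z\Delta H-z^2\Delta X}\,\Phi_{\mu(\bu,\bv)}(z).
\end{equation}
Fix $\rho>0$ with $\pm2\rho\in I_\mu$, and angles $3\pi/4=\varphi_1>\varphi_2>\dots>\pi/2$. From now on $\rC_e$ is the boundary of $\{|\arg z|\ge\varphi_e,\ |z|\ge\rho/e\}$, oriented upward, and $\Gamma$ is the boundary of $\{|\arg z|\le\pi/4,\ |z|\ge\rho\}$, oriented downward.

\begin{prop}\label{prop:limit}
Let the points $\bu_p$ lie on one horizontal line and the points $\bv_l$ on another, with $\bu_p\le\bv_l$. Assume that $X(\bu_p)\to x_p$ and $X(\bv_l)\to y_l$, where both lists are strictly increasing, and that every $\mu(\bu_p,\bv_l)$ tends to the same regular $\mu$. Assume also that the parameters of the columns between the sources, and of those between the targets, tend to infinity uniformly. Then for all real $f_p,g_l$,
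\[
\prob(\bL(\bu_p,\bv_l)\le g_l-f_p\text{ for all }p,l)\to\det(\mathrm I+\mathsf K_\mu).
\]
Here $\mathsf K_\mu$ is given by \eqref{eq:K} with $B=1/\Phi_\mu$, $\psi_l(z)=e^{-g_lz-y_lz^2}$ and $\chi_p(z)=e^{f_pz+x_pz^2}$, and the determinant is defined by its series. The limit is continuous in $(f,g)$.
\end{prop}

\begin{proof}
Use Proposition \ref{prop:fred} with $\mathsf f_p=H(\bu_p)+f_p$ and $\mathsf g_l=H(\bv_l)+g_l$. These are correctly ordered for large $N$, because consecutive differences of $H$ tend to infinity. For fixed $N$, the integrand in each term of the Fredholm series decays exponentially in each variable inside the relevant sector. So we may open the closed contours to the ones above.

The variable $u$ appears through the products $\psi_l\chi_p/B$, and $v$ through their reciprocals. By \eqref{eq:symbol}, each product equals $e^{-(g_l-f_p)z-z^2\Delta X}\Phi_\nu(z)$ with $\nu=\mu(\bu_p,\bv_l)$. It converges pointwise on the contours to the stated limit. The ratios $\psi_l/\psi_{l'}$ and $\chi_p/\chi_{p'}$ converge as well, since the sum of $a^{-3}$ between sources or between targets tends to $0$. It remains to dominate the integrands.

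On a ray $z=re^{\ri\varphi}$,
\[
\frac{\rd}{\rd r}\log|\Phi_\nu(z)|=r^2\int\frac{\cos3\varphi-\theta r\cos2\varphi}{|1-\theta z|^2}\,\nu(\rd\theta).
\]
On the rays of $\Gamma$ and $\rC_1$ we have $\cos2\varphi=0$ and $|e^{-z^2\Delta X}|=1$. The derivative is negative on $\Gamma$ and positive on $\rC_1$, and its absolute value is at least $c\int r^2(1+\theta^2r^2)^{-1}\nu(\rd\theta)$. This bound increases with $r$. For $\nu=\mu$ it tends to infinity, by regularity. It therefore exceeds any given constant for $r\ge r_0$ and $N\ge N_0$. Thus the products are $O(e^{-|u|})$ on $\Gamma$ and their reciprocals are $O(e^{-|v|})$ on $\rC_1$, uniformly in large $N$.

Each ratio in \eqref{eq:X} is $e^{\kappa w}\prod[(1+w/a)e^{-w/a}]^{-1}$. Here $\kappa$ is a constant, and the product runs over the columns between two sources or two targets. For $w=re^{\ri\varphi}$ with $\pi/2<|\varphi|<3\pi/4$,
\[
\frac{\rd}{\rd r}\log\big|(1+w/a)e^{-w/a}\big|=-\frac{r(a\cos2\varphi+r\cos\varphi)}{a|a+w|^2}\ge c\,\frac{\min(r,a)}{a^2}.
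\]
The sum of $a^{-2}$ over these columns has a positive limit, and the smallest $a$ tends to infinity. So these ratios are $O(e^{-|w|})$ too.

The contours are at positive distances from each other. Hence $|\mathsf K(u,u')|\le C\max_l|\psi_l(u)/B(u)|\,\max_p|\chi_p(u')|$. By Hadamard's inequality, the $k$-th integrand of the series is at most $C^kk^{k/2}\prod_ie^{-|u_i|}/k!$. Dominated convergence gives both assertions.
\end{proof}

For one source and one target the proposition applies to any pair of lattice points. We denote the limit by $F_{\mu,y-x}(g-f)$.

Every regular $\mu$ arises as a limit. To see this, place its first $N$ numbers $\theta_k$ in a block of columns and rows, and give all other columns and rows one parameter $A$. Take $\tau_N>0$ with $\tau_N\to\tau$, and $A$ so large that $\tau_NA/(1+\sum_{k\le N}\theta_k^2)\to\infty$. Choose $\bu$ and $\bv$ with $X\to0$, about $\tau_NA^3/4$ steps southwest and northeast of the block in each coordinate. Then $\mu(\bu,\bv)\to\mu$, and every slice through $\bu$ or $\bv$ is fine. A diagonal argument with these models shows that $F_{\mu,y}(g)$ is continuous in regular $\mu$.

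\section{Tightness}\label{sec:tight}

\subsection{Stationary models}

Fix a corner $\bu$, and take $w,z$ with $a+w$, $a+z$, $b-w$, $b-z$ positive for all the columns and rows considered. Define $G^{w,z}$ on the quadrant at $\bu$ by the recursion of Section \ref{sec:formula}, with $G^{w,z}(\bu)=0$. Its boundary increments are independent exponentials, of rate $a_i+w$ on the horizontal axis and $b_j-z$ on the vertical axis. We couple them monotonically in $w$ and $z$.

The model $G^z=G^{z,z}$ is stationary \cite{Emr16}. That is, along any slice its edge increments are independent, have the boundary laws, and are independent of the weights above the slice. In particular, its increments in any subquadrant form a model of the same kind. By the Lindeberg form of Donsker's theorem, along a fine slice the increments of $G^z-H$ converge to those of $W(x)-2zx$.

Let $\Hor_z(\bu,\bv)$ be the event that the maximizing path for $G^z(\bv)$ enters the quadrant at $\bu$ through its horizontal side. Let $\Ver_z(\bu,\bv)$ be the complement. The identity in the next lemma is due to Rains \cite{Rai00}, and its use for exit points to Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS23}.

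\begin{lm}\label{lm:rains}
Write $\Psi=\Psi_{\bu,\bv}$. Then $\E e^{(w-z)G^{w,z}(\bv)}=\Psi(w)/\Psi(z)$. For $\lambda>0$, provided all the arguments are admissible,
\begin{equation}\label{eq:exit}
\prob(\Hor_z(\bu,\bv))^2\le\frac{\Psi(z-\lambda)^2}{\Psi(z)\Psi(z-2\lambda)},\qquad
\prob(\Ver_z(\bu,\bv))^2\le\frac{\Psi(z)\Psi(z+2\lambda)}{\Psi(z+\lambda)^2}.
\end{equation}
\end{lm}

\begin{proof}
Write $G^{w,z}(\bv)$ as the sum of its increments along the bottom and right sides of the rectangle. Tilting by the first sum changes the rates $a_i+w$ to $a_i+z$, and gives the factor $\prod(a_i+w)/(a_i+z)$. The tilted model is stationary, so the second sum gives $\prod(b_j-z)/(b_j-w)$.

On $\Hor_z$ we have $G^{z-\lambda,z}(\bv)=G^{z-\lambda,z-2\lambda}(\bv)$, because raising the horizontal weights and lowering the vertical ones keeps the entry horizontal. Hence $\prob(\Hor_z)\le\E\exp\frac\lambda2(G^{z-\lambda,z-2\lambda}(\bv)-G^{z-\lambda,z}(\bv))$. Now apply the Cauchy--Schwarz inequality and the identity. The second bound follows by transposition.
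\end{proof}

\begin{lm}\label{lm:exit}
Let $\mu$ be regular and $\eta>0$.
\begin{enumerate}[(i)]
\item If $\mu(\bu,\bv)\to\mu$ and $X(\bv)-X(\bu)$ is bounded, then there are $z_-,z_+\in I_\mu$ such that $\Hor_{z_-}(\bu,\bv)$ and $\Ver_{z_+}(\bu,\bv)$ each have probability at least $1-\eta$ for large $N$.
\item For each $z\in I_\mu$ there is $K=K(z,\mu,\eta)$ with the following property. Suppose $\mu(\by,\bv)$ is dominated by measures in $\cM$ converging to $\mu$. Then for large $N$, $\prob(\Hor_z(\by,\bv))\le\eta$ if $X(\by)\ge X(\bv)+K$, and $\prob(\Ver_z(\by,\bv))\le\eta$ if $X(\by)\le X(\bv)-K$.
\end{enumerate}
\end{lm}

\begin{proof}
An atom at $\theta\neq 0$ has mass at least $|\theta|^3$. So every compact subset of $I_\mu$ is admissible for large $N$. The bounds \eqref{eq:exit} are exponentials of second differences of $\log\Psi$, and $(\log\Psi)''=-2\Delta X+\Lambda'$ by \eqref{eq:symbol}. In (ii), $\Lambda'$ is bounded near $z$, which gives the claim.

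For (i) it suffices, by symmetry, to find $z_+$. If $\sup I_\mu$ is finite, then $\Phi_\mu$ has a pole there, and the second difference with fixed small $\lambda$ tends to infinity as $z\uparrow\sup I_\mu$. Otherwise $\mu$ is supported on $(-\infty,0]$, and $\Lambda_\mu'(z)$ increases to $\int\mu(\rd\theta)/|\theta|=\infty$ as $z\to\infty$.
\end{proof}

\subsection{Tightness of the sheets}

Let $\Sigma,\Sigma'$ be fine slices with $\mu(\Sigma(0),\Sigma'(0))\to\mu$ regular. Between these two points, $\sum a^{-2}-\sum b^{-2}\to0$, while $\sum a^{-2}+\sum b^{-2}\to\infty$ by regularity. So both sums diverge. It follows that for bounded $x,y$ we eventually have $\Sigma(x)\le\Sigma'(y)-(1,1)$, and $\mu(\Sigma(x),\Sigma'(y))\to\mu$.

Think of $\omega(i,j)$ as sitting in the unit cell with northeast corner $(i,j)$. A path of cells crosses a slice through one edge $e$. We write $e^-\le e^+$ for the endpoints of $e$.

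\begin{prop}\label{prop:tight}
The functions $\bL(\Sigma(x),\Sigma'(y))$ are tight for uniform convergence on compact sets, with continuous limit points. In particular $F_{\mu,y}$ is a distribution function.
\end{prop}

\begin{proof}
We first control increments by the comparison method of Cator and Pimentel \cite{CP15}. Fix $\bu=\Sigma(x)$. Let $\bv$ precede $\bv'$ in the window $|X|\le K$ of $\Sigma'$. On $\Hor_{z_-}(\bu,\Sigma'(-K))$, the maximizing path for $G^{z_-}(\bv)$ also enters horizontally, so it meets the geodesic from $\bu$ to $\bv'$. Exchanging their final parts gives the upper bound in
\[
G^{z_+}(\bv')-G^{z_+}(\bv)\le\rL(\bu,\bv')-\rL(\bu,\bv)\le G^{z_-}(\bv')-G^{z_-}(\bv).
\]
The lower bound holds in the same way on $\Ver_{z_+}(\bu,\Sigma'(K))$. By Lemma \ref{lm:exit}(i), both events are likely for suitable $z_\pm$. After subtracting the increments of $H$, the outer terms converge to Brownian increments.

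The same exchange of paths shows that the middle term is monotone as $\bu$ moves along $\Sigma$. So the two extreme sources in a window control all the others. This gives asymptotic equicontinuity in $y$, uniformly for bounded $x$. Rotating the lattice by $\pi$ gives the same in $x$.

It remains to bound $\bL(\bu,\bv)$ for $\bu=\Sigma(0)$ and $\bv=\Sigma'(0)$. Fix $z<w$ in $I_\mu$. Since $\rL(\bu,\bv)\le G^{w,z}(\bv)$, Lemma \ref{lm:rains} and \eqref{eq:symbol} give an exponential upper tail.

For the lower tail, start $G^z$ from the southwest corner of the window $|X|\le K$ of $\Sigma$. Apply Lemma \ref{lm:exit}(ii) at $\by=\Sigma(\pm K)$. For large $K$, with high probability the maximizing path to $\bv$ crosses $\Sigma$ inside the window, and then
\begin{equation}\label{eq:Gwindow}
G^z(\bv)=\max_{e\text{ in the window}}\big[G^z(e^+)+\rL(e^-,\bv)\big].
\end{equation}
Both $G^z-H$ and $\bL(\cdot,\bv)$ have tight oscillations on the window. So $G^z(\bv)-G^z(\bu)-\rL(\bu,\bv)$ is bounded above in probability. By stationarity, for the models with corner $\bu$, the difference $G^z(\bv)-\rL(\bu,\bv)$ is bounded above in probability. The same holds for $w$.

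Now $G^{z,w}\le\max(G^z,G^w)$. Lemma \ref{lm:rains}, with the negative exponent $z-w$, shows that $G^{z,w}(\bv)-\Delta H$ is bounded below in probability. Hence so is $\bL(\bu,\bv)$.
\end{proof}

\begin{lm}\label{lm:cross}
Let $\mu(\bu,\bv)\to\mu$ be regular, with $X(\bu)$ and $X(\bv)$ bounded. Let $\Sigma$ be a fine slice containing a point $\by_0$ with $X(\by_0)$ bounded and $\bu\le\by_0\le\bv-(1,1)$. Then the position at which the geodesic from $\bu$ to $\bv$ crosses $\Sigma$ is tight.
\end{lm}

\begin{proof}
Choose $z$ for which $\Hor_z(\bu,\bv)$ is likely. On this event the geodesic lies weakly northwest of the maximizing path for $G^z(\bv)$. Let $\by=\Sigma(K)$ with $K$ large. If $\by$ is not in the interior of the rectangle, the geodesic cannot cross $\Sigma$ after $\by$. Otherwise $\Ver_z(\by,\bv)$ is likely, by Lemma \ref{lm:exit}(ii). Both paths then pass northwest of $\by$. The other side is symmetric.
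\end{proof}

By the ordering of geodesics, Lemma \ref{lm:cross} holds uniformly for endpoints in bounded windows of fine slices. We also have the exact decomposition
\begin{equation}\label{eq:compose}
\bL(\bu,\bv)=\max_{e\in\Sigma}\big[\bL(\bu,e^+)+\bL(e^-,\bv)+H(e^+)-H(e^-)\big],
\end{equation}
in which $H(e^+)-H(e^-)\to0$ on windows. Hence the composition law passes to subsequential limits.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first consider two slices. By Proposition \ref{prop:tight}, it suffices to fix finitely many points $\bu_p=\Sigma(x_p)$ and $\bv_l=\Sigma'(y_l)$, and to show that the joint law of the $\bL(\bu_p,\bv_l)$ has a limit depending only on $\mu$, $x$ and $y$. We use two external results. The first extends the interchangeability of tandem queues \cite{Web79}.

\begin{thm}[\cite{Dau22,BEMSS25}]\label{thm:perm}
Fix two horizontal lines. The joint law of the passage times from the points of the lower line to the points of the upper line is unchanged if the parameters of the rows between the lines are permuted.
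\end{thm}

\begin{thm}[Dauvergne and Zhang \cite{DZ24}]\label{thm:DZ}
Let $\cL'(x,s;y,t)$ be a random function defined for rational $s<t$ and continuous in $(x,y)$. Suppose it is independent over disjoint time intervals and satisfies the composition law. Suppose also that for all $s<t$ and all finite lists, the probabilities $\prob(\cL'(x_p,s;y_l,t)\le g_l-f_p\text{ for all }p,l)$ agree with those of $\cL$. Then $\cL'$ has the law of $\cL$ restricted to rational times.
\end{thm}

\subsection{Changing the slices}

The next lemma is a version of slow decorrelation \cite{CFP12}.

\begin{lm}\label{lm:slow}
Fix a regular $\mu$, $y\in\R$ and $\eta>0$. There are $\epsilon_0>0$ and a neighborhood $\mathcal N$ of $\mu$ such that the following holds. Let $\bu\le\bv\le\bv'$, with $X(\bv)-X(\bu)\to y$ and $X(\bv')-X(\bv)\to0$. Suppose that $\mu(\bu,\bv)$ tends to a regular $\mu'\in\mathcal N$, and that $\mu(\bv,\bv')\to\nu+\epsilon\delta_0$ with $\nu\in\cM$, $0<\epsilon\le\epsilon_0$ and $\nu(\R)\le\epsilon$. Then
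\[
\limsup\prob\big(|\bL(\bu,\bv')-\bL(\bu,\bv)|>\eta\big)\le\eta.
\]
\end{lm}

\begin{proof}
We have $\bL(\bu,\bv')\ge\bL(\bu,\bv)+\bL(\bv,\bv')$. As $\epsilon\to0$ and $\mu'\to\mu$, the limit laws of the first two variables both tend to $F_{\mu,y}$. By scaling, the limit of $\epsilon^{-1/3}\bL(\bv,\bv')$ has law $F_{\hat\nu+\delta_0,0}$ with $\hat\nu(\R)\le1$. These laws are tight, since the measures $\hat\nu+\delta_0$ form a compact set of regular measures. So $\bL(\bv,\bv')$ is small in probability. Apply $\arctan$ to both sides of the inequality. Their difference is nonnegative and has small mean, and tightness finishes the proof.
\end{proof}

Only the parameters in the smallest rectangle $R$ containing the $\bu_p$ and $\bv_l$ matter. To \emph{extend by $\epsilon$}, give all columns to the right of $R$ and all rows above $R$ one parameter $A=A_N$, which tends to infinity as fast as we please. Take the horizontal line $\lfloor\epsilon A^3/2\rfloor$ rows above $R$, and on it the points $\bv_l'$ with $X(\bv_l')=X(\bv_l)+O(A^{-2})$. This line is a fine slice, and $\mu(\bv_l,\bv_l')\to\epsilon\delta_0$.

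\begin{lm}\label{lm:horizontal}
The slices may be replaced by horizontal fine slices, without changing the limits $\mu,x_p,y_l$, so that each $\bL(\bu_p,\bv_l)$ changes by $o(1)$ in probability. The same holds with vertical slices.
\end{lm}

\begin{proof}
Extend by $\epsilon$ at the targets, and in the rotated way at the sources. Apply Lemma \ref{lm:slow} twice, and let $\epsilon=\epsilon_N\to0$ slowly enough. For vertical slices, transpose the lattice. This exchanges $a$ and $b$ and changes the signs of $X$ and $\theta$.
\end{proof}

\subsection{The case $\mu=\tau\delta_0$}

By scaling we may take $\tau=1$, and by Lemma \ref{lm:horizontal} we may take horizontal slices. Replace the parameters outside $R$ by $N$. All parameters now tend to infinity uniformly, so every horizontal line is fine. Moving up one line changes the time of its point at position $0$ by $o(1)$. Hence for each rational $s$ there is a line $\Sigma_s$ such that $\Sigma_0=\Sigma$, $\Sigma_1=\Sigma'$ and $\mu(\Sigma_s(0),\Sigma_t(0))\to(t-s)\delta_0$.

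By Proposition \ref{prop:tight}, the passage times between these lines have joint subsequential limits $\cL'$. Such a limit is independent over disjoint intervals. It satisfies the composition law, by Lemma \ref{lm:cross} and \eqref{eq:compose}. By Proposition \ref{prop:limit}, the probabilities in Theorem \ref{thm:DZ} are the same as those for the limit of the homogeneous model, which is $\cL$ by Proposition \ref{prop:DV}. So $\cL'$ has the law of $\cL$. This proves the convergence for $\mu=\tau\delta_0$, and also (a).

\subsection{Adding one atom}\label{sec:atom}

Suppose the convergence is known for a regular $\mu$, and consider a model with limit $\mu+|\theta|^3\delta_\theta$. By transposition we may assume $\theta>0$, and by Lemma \ref{lm:horizontal} that the slices are horizontal. Some row has parameter $b\to1/\theta$. By Theorem \ref{thm:perm} we may move it to the top.

The line $\Sigma''$ just below this row is fine, and the passage times from $\Sigma$ to $\Sigma''$ converge to $\cS_\mu$. Those from $\Sigma''$ to $\Sigma'$ are independent of them, and are partial sums of the weights in the top row. In a window these weights have means $a^{-1}-ba^{-2}+O(a^{-3})$ and variances $a^{-2}(1+o(1))$. The point below $\Sigma'(y)$ has position $y_\theta+o(1)$. By Donsker's theorem, $\bL(\Sigma''(x),\Sigma'(y))$ converges, for $x\le y_\theta$, to
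\[
W(y_\theta)-W(x)-\tfrac2\theta(y_\theta-x)-\theta=\cB_\theta(x,y).
\]
Lemma \ref{lm:cross} and \eqref{eq:compose} show that the passage times from $\Sigma$ to $\Sigma'$ converge to $\cS_\mu\circ\cB_\theta$.

By induction, the convergence holds whenever $\tau>0$ and there are finitely many $\theta_k$. Once the convergence is known for all regular $\mu$, the same argument proves Proposition \ref{prop:line}.

\subsection{General regular measures}

Fix $\epsilon>0$. Choose $r>0$ such that $\pm r$ are not atoms of $\mu$, and the restrictions $\nu_+$ and $\nu_-$ of $\mu$ to $(0,r]$ and $[-r,0)$ have mass at most $\epsilon$. Put
\[
\mu_\epsilon=\mu-\nu_+-\nu_-+2\epsilon\delta_0.
\]
Section \ref{sec:atom} applies to $\mu_\epsilon$, and $\mu_\epsilon\to\mu$ as $\epsilon\to0$. We show that every subsequential limit law for $\mu$ is the limit, as $\epsilon\to0$, of the corresponding law for $\cS_{\mu_\epsilon}$. That limit does not depend on the model, so this completes the proof for two slices.

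Take horizontal slices. Let $J$ be the set of rows with $r_N<\theta\le r$, where $r_N\to0$ so slowly that their contribution to $\mu(\bu_p,\bv_l)$ tends to $\nu_+$. Extend by $2\epsilon$, with $A/(1+\sum_J\theta^2)\to\infty$, and call the new targets $\bv_l''$. By Lemma \ref{lm:slow}, $\bL(\bu_p,\bv_l'')$ is close to $\bL(\bu_p,\bv_l)$ in probability, when $N\to\infty$ and then $\epsilon\to0$.

Now move the rows of $J$, and half of the new rows, to the top. By Theorem \ref{thm:perm}, the joint law of the $\bL(\bu_p,\bv_l'')$ does not change. On the line just below the moved rows, choose $\bv_l'$ with $X(\bv'_l)\to y_l$. By the choice of $A$, these points lie among the new columns, their line is fine, and
\[
\mu(\bu_p,\bv_l')\to\mu-\nu_++\epsilon\delta_0,\qquad\mu(\bv_l',\bv_l'')\to\nu_++\epsilon\delta_0.
\]
By Lemma \ref{lm:slow} again, $\bL(\bu_p,\bv_l')$ is close to $\bL(\bu_p,\bv_l'')$ in the reordered model. We have thus replaced $\mu$ by $\mu-\nu_++\epsilon\delta_0$, with an error in law that vanishes with $\epsilon$. Make the slices vertical by Lemma \ref{lm:horizontal}, and repeat the argument with columns. This removes $\nu_-$ and gives a model with limit $\mu_\epsilon$, as required.

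\subsection{The remaining statements}

For several slices, the passage times between windows of consecutive slices use disjoint sets of weights. So they converge jointly to independent sheets. Lemma \ref{lm:cross} and \eqref{eq:compose} then give \eqref{eq:main}. Applying this to two of the models of Section \ref{sec:formula}, placed one after the other, gives the semigroup property in (b). Continuity in $\mu$ follows by a diagonal argument with the same models.

Statement (e) is Proposition \ref{prop:limit}. Statement (c) is the limit of \eqref{eq:Gwindow}, with $\bv$ running over a window of $\Sigma'$, since the increments of $G^z-H$ converge to those of $W(x)-2zx$ on both slices.

For (d), take a model of Section \ref{sec:formula} with limit $\mu$. Let $\Sigma$ consist of the two axes of the quadrant at $\bu$. Along $\Sigma$, the function $G^{w,z}-H+H(\bu)$ converges to $W(x)-2x(w\mathbf 1_{x>0}+z\mathbf 1_{x<0})$.

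We check that the entry point for $G^{w,z}(\bv)$ is tight. Choose $z_-<w$ with $\Hor_{z_-}(\bu,\bv)$ likely. By the monotone coupling, the best horizontal entry point for parameter $w$ lies weakly to the left of the one for $z_-$. The latter is tight, by Lemma \ref{lm:exit}(ii). The vertical axis is treated in the same way. So $G^{w,z}(\bv)-\Delta H$ converges in law to the supremum in \eqref{eq:LK}.

For small $\eta>0$ we have $G^{w,z}\le\max(G^{w,z-\eta},G^{w+\eta,z})$. By Lemma \ref{lm:rains}, the exponential moments of $G^{w,z}(\bv)-\Delta H$ of order $w-z+\eta$ are therefore bounded. Thus the identity of that lemma passes to the limit, and by \eqref{eq:symbol} it becomes \eqref{eq:LK}. Finally, the Taylor coefficients of $\Lambda_\mu$ at $0$ are the moments of the compactly supported measure $\mu$, so they determine it. \qed

\section{Applications}\label{sec:iid}

\begin{proof}[Proof of Theorem \ref{thm:iid}]
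Multiply all parameters by $\sigma$, which divides $\bL$ by $\sigma$. Take the horizontal lines $j=\lfloor Ns\rfloor$ as slices, and set $X(0,0)=0$. In all three cases $\sigma\ge cN^{1/3}$ for some $c>0$, and $\sigma^2=o(N)$.

Since $\E a^{-3}<\infty$, the following hold almost surely, uniformly over $O(N)$ columns. The largest $1/a_i$ is $o(N^{1/3})$. By the Marcinkiewicz--Zygmund law, the partial sums of $a_i^{-2}-\E a^{-2}$ are $o(N^{2/3})$. Hence, locally uniformly in $x$,
\begin{equation}\label{eq:position}
X(\bu_N(x,s))=x-\xi_N(s)+o(1),\qquad\xi_N(s)=\frac1{2\sigma^2}\sum_{1\le j\le Ns}(b_j^{-2}-\E b^{-2}).
\end{equation}
The slices are therefore fine as long as $\xi_N(s)$ stays bounded.

In case (i), the same two facts hold for the $b_j$, so $\xi_N\to0$ and the largest $|\theta|$ tends to $0$. By the law of large numbers, the measure between the lines $s$ and $t$ tends to $(t-s)\delta_0$ almost surely. Theorem \ref{thm:main} applies to each realization.

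In cases (ii) and (iii), the columns contribute time $O(N/\sigma^3)\to0$. We use the classical limit theorems for regularly varying summands \cite{Res07}.

In case (ii), $\prob(b^{-3}>y)\sim c/y$, so $\sum_{j\le Ns}b_j^{-3}/(cN\log N)\to s$ in probability. The largest $1/b_j$ is of order $N^{1/3}=o(\sigma)$, and the centered sums of $b_j^{-2}$ are of order $N^{2/3}=o(\sigma^2)$. So $\xi_N\to0$ and the measures tend to $(t-s)\delta_0$, in probability.

In case (iii), the points $(j/N,1/(\sigma b_j))$ converge to $\Pi$, jointly with $\xi_N\to\xi$ at finitely many times. The rows with $\theta\le r$ contribute expected time $O(r^{3-\gamma})$. So the measures between the lines converge jointly to the $\mu_{s,t}$.

In both cases, Skorokhod's representation makes these convergences almost sure. Theorem \ref{thm:main}, applied conditionally on the parameters, and \eqref{eq:position} then give the stated limits.

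The composition law for $\cL_\gamma$ is inherited from the $\cS_{s,t}$. The sheets $\cS_\mu$ are translation invariant, so $\cL_\gamma$ is too. For the same reason, the conditional law of $\cL_\gamma(\cdot,s;\cdot,t)$ given $\Pi$ depends only on the part of $\Pi$ in $(s,t]\times(0,\infty)$. This gives stationary independent increments. The one-point laws are mixtures of the continuous distribution functions $F_{\mu,y}$, so they have no atoms. Finally, the map $(s,\theta)\mapsto(\lambda^\gamma s,\lambda\theta)$ preserves the law of $\Pi$ and multiplies $\xi$ by $\lambda^2$. Together with \eqref{eq:scaling}, this proves \eqref{eq:stable}.
\end{proof}

\end{document}
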